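\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newcommand{\eps}{\varepsilon}
\newcommand{\sm}{\setminus}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cP}{\mathcal P}
\newcommand{\one}{\mathbf 1}

\title{Triangle-tilings and clique factors:\\ the sharp dependence on the independence number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Balogh, McDowell, Molla and Mycroft proved that an $n$-vertex graph with $\delta(G)\ge(1/3+\eps)n$ and $\alpha(G)=o(n)$ has a triangle-tiling covering all but at most four vertices, and a perfect one if $3\mid n$ and there is no divisibility barrier. We remove the assumption that $\alpha(G)$ is small: both conclusions hold whenever $\delta(G)\ge n/3+\alpha(G)+\eps n$ and $n$ is large. For $r\ge4$ we show that $\delta(G)\ge(1-2/r)n+\alpha(G)+\eps n$ forces a $K_r$-factor when $r\mid n$. These bounds are asymptotically best possible in the whole range $\alpha(G)\le n/r$, from the Ramsey--Tur\'an regime to the Hajnal--Szemer\'edi theorem. As a corollary, Reed's $\omega,\Delta,\chi$ conjecture holds up to an additive error $o(n)$.
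\end{abstract}

\section{Introduction}

A \emph{$K_r$-tiling} of a graph $G$ is a family of disjoint $r$-cliques. It is a \emph{$K_r$-factor} if it covers $V(G)$. We write $\delta(G)$ for the minimum degree and $\alpha(G)$ for the independence number.

\subsection{Previous results}

Corr\'adi and Hajnal \cite{CH} (for $r=3$) and Hajnal and Szemer\'edi \cite{HS} proved that an $n$-vertex graph with $r\mid n$ and $\delta(G)\ge(1-1/r)n$ has a $K_r$-factor. Balogh, Molla and Sharifzadeh \cite{BMS} showed that if $\alpha(G)=o(n)$, then minimum degree $(1/2+o(1))n$ suffices for $r=3$. Balogh, McDowell, Molla and Mycroft \cite{BMMM} showed that between $n/3$ and $n/2$ the only obstruction is divisibility. They call a partition $(A,B)$ of $V(G)$ a \emph{divisibility barrier} if $|A|\equiv1$ and $|B|\equiv2\pmod 3$, no triangle has exactly two vertices in $B$, and no two disjoint triangles each have exactly two vertices in $A$.

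\begin{thmA}[{\cite[Theorem 1.2]{BMMM}}]
For every $\mu>0$ there are $\gamma,n_0>0$ such that every graph $G$ on $n\ge n_0$ vertices with $\delta(G)\ge(1/3+\mu)n$ and $\alpha(G)\le\gamma n$ has a triangle-tiling covering all but at most four vertices. If also $3\mid n$ and $G$ has no divisibility barrier, then $G$ has a triangle factor.
\end{thmA}

For $r\ge4$ and $r\mid n$, Knierim and Su \cite{KS} proved that $\delta(G)\ge(1-2/r+\mu)n$ and $\alpha(G)\le\gamma n$ force a $K_r$-factor. There are also versions in which independent sets are replaced by $K_\ell$-free sets \cite{NP,HMWY,CHY}; in particular Han, Morris, Wang and Yang \cite{HMWY} generalised the first assertion of Theorem~A in this way. All these results require $\gamma$ to be sufficiently small in terms of $\mu$. To my knowledge, the minimum degree threshold was not known for any fixed $\gamma\in(0,1/r)$.

\subsection{New results}

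We determine the threshold asymptotically for every $\gamma$ and every $r\ge 3$.

\begin{theorem}\label{thm:tri}
For every $\eps>0$ there is $n_0$ such that the following holds. Let $G$ be a graph on $n\ge n_0$ vertices with
\[
\delta(G)\ge n/3+\alpha(G)+\eps n .
\]
\begin{enumerate}
\item[(a)] $G$ has a triangle-tiling covering all but at most four vertices.
\item[(b)] If $3\mid n$ and $G$ has no divisibility barrier, then $G$ has a triangle factor.
\end{enumerate}
\end{theorem}

For larger cliques a local hypothesis is enough. Let $\alpha(v)\le\alpha(G)$ be the largest size of an independent set containing the vertex $v$.

\begin{theorem}\label{thm:clique}
For every $r\ge3$ and $\eps>0$ there is $n_0$ such that the following holds. Let $G$ be a graph on $n\ge n_0$ vertices, where $r\mid n$, such that
\[
d(v)\ge(1-2/r)n+\alpha(v)+\eps n\qquad\text{for every }v\in V(G).
\]
If $r=3$, assume also that $\delta(G)\ge(1/2+\eps)n$. Then $G$ has a $K_r$-factor.
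\end{theorem}

Theorem~\ref{thm:clique} contains the theorems of \cite{BMS} and \cite{KS} quoted above. For example, the hypothesis $\alpha(G)=o(n)$ of \cite{BMS} can be replaced by $\alpha(G)\le n/6$. Since $\alpha(G)\le n-\delta(G)$, it also contains the asymptotic form of the Hajnal--Szemer\'edi theorem. The following construction shows that the dependence on $\alpha$ is optimal everywhere in between.

\begin{proposition}\label{prop:sharp}
Let $r\ge3$ and $0\le\mu<\min\{\gamma,1/r\}$. For all large $n$ there is an $n$-vertex graph $G$ with $\delta(G)\ge(1-2/r+\mu)n$ and $\alpha(G)\le\gamma n$ in which every $K_r$-tiling misses $\Omega(n)$ vertices.
\end{proposition}

\begin{proof}
Fix $a$ with $\mu<a<\min\{\gamma,1/r\}$. Partition the vertices into sets $I,C,D$ with $|I|=\lfloor an\rfloor$ and $|C|=\lceil(1-2/r+\mu)n\rceil$. Join each vertex of $C$ to all other vertices. On $D$ put a triangle-free graph with independence number $o(n)$ \cite{Er}, and add no other edges. Then $\delta(G)\ge|C|$ and $\alpha(G)\le an+o(n)$.

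Give the vertices of $I,D,C$ weights $2,1,0$ respectively. Every clique has weight at most $2$, so a $K_r$-tiling covers weight at most $2n/r$. The total weight is $(2/r+a-\mu)n-O(1)$, so at least $(a-\mu)n/2-O(1)$ vertices are missed.
\end{proof}

Thus \emph{Theorem~A holds for every $\gamma<\mu$, and when $\mu<1/3$ it fails for every $\gamma>\mu$.} More generally, among graphs with $\alpha(G)\le\gamma n$, the minimum degree threshold for a $K_r$-factor (for $r=3$, for a tiling missing at most four vertices) is
\[
\bigl(1-2/r+\min\{\gamma,1/r\}+o(1)\bigr)n .
\]
The number four cannot be lowered, as two disjoint copies of $K_{3m+2}$ show \cite{BMMM}. We do not determine the lower-order term.

In the complement graph, Theorem~\ref{thm:clique} is a statement about colourings. Reed \cite{Re} conjectured that $\chi(H)\le\lceil(\Delta(H)+1+\omega(H))/2\rceil$ for every graph $H$, and King \cite{Ki} proposed a local strengthening. Reed's bound is known for the fractional chromatic number \cite{MR}, and for large $\Delta$ it is known that $\chi\le\lceil0.881(\Delta+1)+0.119\,\omega\rceil$ \cite{HJK}. We obtain both conjectures asymptotically for graphs of linear maximum degree. Let $\omega(v)$ be the largest size of a clique containing $v$.

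\begin{corollary}\label{cor:reed}
For every $\eps>0$ and all large $n$, every $n$-vertex graph $H$ satisfies
\[
\chi(H)\le\max_{v\in V(H)}\frac{d(v)+1+\omega(v)}2+\eps n .
\]
\end{corollary}

\subsection{Method}

The proof of Theorem~A finds edges inside the clusters of a regular partition. This fails when independent sets can be much larger than clusters, and we do not use the regularity lemma. Instead we study a linear program for fractional tilings in which a pair of vertices may carry large weight only as part of a point of the matching polytope. The main new step (Section~\ref{sec:lp}) is a duality argument showing that this program has a perfect solution. Section~\ref{sec:round} rounds that solution, Section~\ref{sec:abs} constructs absorbers, and Section~\ref{sec:final} deduces the results above.

Several ideas are borrowed. Counting the vertices with exactly one non-neighbour in a clique goes back to Fajtlowicz \cite{Fa}, and also underlies the fractional version of Reed's bound. Our rounding lemma is a variant of a theorem of Kahn and Kayll \cite{KK}. We prove it directly, merging matchings in the manner of Chekuri, Vondr\'ak and Zenklusen \cite{CVZ}. Absorbers made from chains of overlapping cliques were used in \cite{KS,HMWY}.

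\section{Notation and quoted results}

We count every vertex as a non-neighbour of itself. For an $n$-vertex graph $G$ put
\[
\rho(G)=\max_{v\in V(G)}\bigl(n-d(v)+\alpha(v)\bigr).
\]
The displayed hypothesis of Theorem~\ref{thm:clique} says that $\rho(G)\le(2/r-\eps)n$. Adding edges or deleting vertices cannot increase $\rho$. In particular,
\begin{equation}\label{eq:inherit}
\rho(G)\le(2/r-\eps)n\ \text{ and }\ |W|\le\eps n/2
\quad\Longrightarrow\quad
\rho(G-W)\le(2/r-\eps/2)(n-|W|).
\end{equation}

Besides linear programming duality, we use three published results.

\begin{theorem}[Edmonds \cite{Ed}]\label{thm:edmonds}
Let $H$ be a graph and $m:E(H)\to\mathbb R_{\ge0}$. Suppose that $\sum_{e\ni v}m(e)\le1$ for every vertex $v$, and $\sum_{e\subseteq B}m(e)\le(|B|-1)/2$ for every vertex set $B$ of odd size. Then $m$ is a convex combination of indicator functions of matchings of $H$.
\end{theorem}

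A \emph{fractional matching} of a hypergraph is a nonnegative weighting of its edges with total weight at most $1$ at every vertex. We write $|g|$ for the total weight of a weighting $g$. The next result is the fractional form of the Frankl--R\"odl--Pippenger theorem.

\begin{theorem}[Kahn \cite{Ka}]\label{thm:kahn}
For all $r$ and $\theta>0$ there is $\kappa>0$ with the following property. Let $g$ be a fractional matching of a hypergraph whose edges have size at most $r$. If the edges containing any two given distinct vertices have total weight at most $\kappa$, then the hypergraph has a matching of size at least $(1-\theta)|g|$.
\end{theorem}

A \emph{$t$-absorber} for an $r$-set $T\subseteq V(G)$ is a set $S\subseteq V(G)\sm T$ of size $rt$ such that both $G[S]$ and $G[S\cup T]$ have $K_r$-factors.

\begin{lemma}[Nenadov and Pehova {\cite[Lemma 2.2]{NP}}]\label{lem:np}
For all $r,t$ and $\gamma>0$ there is $\xi>0$ such that the following holds for large $n$. Suppose that every $r$-set in an $n$-vertex graph $G$ has at least $\gamma n$ disjoint $t$-absorbers. Then there is a set $Z$ of at most $\gamma n$ vertices such that $G[Z\cup U]$ has a $K_r$-factor whenever $U\subseteq V(G)\sm Z$, $|U|\le\xi n$ and $r$ divides $|Z|+|U|$.
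\end{lemma}

Throughout Sections~\ref{sec:lp}--\ref{sec:abs}, $r\ge3$ is fixed and $G$ has $n$ vertices.

\section{A perfect fractional tiling}\label{sec:lp}

A \emph{marked clique} is a pair $q=(Q,M)$, where $Q$ is an $r$-clique of $G$ and $M$ is a possibly empty matching inside $Q$. The pairs in $M$ are \emph{marked}, and the other pairs in $Q$ are \emph{unmarked}. For a nonnegative weighting $f$ of the marked cliques, a vertex $v$ and a pair of vertices $e$, define
\[
\ell(v)=\sum_{q:\,v\in Q}f(q),\qquad
m(e)=\sum_{q:\,e\in M}f(q),\qquad
p(e)=\sum_{q:\,e\subseteq Q,\ e\notin M}f(q).
\]
Let $0<\eta\le1$. Call $f$ \emph{$\eta$-admissible} if
\[
\ell(v)\le1,\qquad \sum_{e\subseteq B}m(e)\le\frac{|B|-1}2,\qquad p(e)\le\eta
\]
for all vertices $v$, all vertex sets $B$ of odd size at least $3$, and all pairs $e$. Let $F_\eta(G)$ be the maximum of $|f|$ over all $\eta$-admissible $f$. Clearly $F_\eta(G)\le n/r$.

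The dual program has nonnegative variables $y_v,z_B,\lambda_e$. Write $z(e)=\sum_{B\supseteq e}z_B$. The dual minimises
\[
\sum_v y_v+\sum_B\frac{|B|-1}2\,z_B+\eta\sum_e\lambda_e
\]
subject to every marked clique $q=(Q,M)$ having \emph{cost}
\begin{equation}\label{eq:cost}
c(q):=\sum_{v\in Q}y_v+\sum_{e\in M}z(e)+\sum_{e\subseteq Q,\ e\notin M}\lambda_e\ \ge\ 1 .
\end{equation}

\begin{lemma}\label{lem:laminar}
There is an optimal dual solution in which any two sets $B$ with $z_B>0$ are disjoint or nested.
\end{lemma}

\begin{proof}
This is the usual uncrossing argument. The optimal solutions form a nonempty compact set. Choose one that maximises $\sum_vy_v$ and, subject to that, the sum of $z(e)$ over all pairs $e$. Suppose that $B,B'$ intersect, are not nested, and have $t=\min\{z_B,z_{B'}\}>0$. Subtract $t$ from $z_B$ and $z_{B'}$.

If $|B\cap B'|$ is odd, add $t$ to $z_{B\cap B'}$ and $z_{B\cup B'}$. If it is even, add $t$ to $z_{B\sm B'}$, to $z_{B'\sm B}$, and to $y_v$ for every $v\in B\cap B'$. Additions to a $z$-variable indexed by a singleton are ignored.

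In both cases the objective is unchanged, and none of the quantities $y_v$ and $y_u+y_v+z(uv)$ decreases. Marked pairs are disjoint, so \eqref{eq:cost} still holds. In the even case $\sum_vy_v$ increases. In the odd case it is unchanged and $\sum_ez(e)$ increases. Both contradict our choice.
\end{proof}

\begin{lemma}\label{lem:gap}
Either $F_\eta(G)=n/r$ or $F_\eta(G)\le\rho(G)/2+r/\eta$.
\end{lemma}

\begin{proof}
Let $f$ be optimal and suppose that $|f|<n/r$. Take a dual solution as in Lemma~\ref{lem:laminar}. Call $q$ \emph{used} if $f(q)>0$. By complementary slackness:
\begin{itemize}
\item every used marked clique has cost $1$;
\item $y_v>0$ implies $\ell(v)=1$, and $\lambda_e>0$ implies $p(e)=\eta$;
\item $z_B>0$ implies $\sum_{e\subseteq B}m(e)=(|B|-1)/2$.
\end{itemize}
Partition $V(G)$ into \emph{blocks}: the maximal sets $B$ with $z_B>0$, and the remaining vertices as singletons. From each block that contains a vertex $x$ with $y_x=0$, choose one such vertex. Let $A$ be the set of chosen vertices. Some vertex has $\ell(v)<1$, so $A\ne\emptyset$. Also $z(xx')=0$ for distinct $x,x'\in A$.

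Say that $s\in Q$ is \emph{idle} in $q=(Q,M)$ if all terms of \eqref{eq:cost} indexed by $s$ or by a pair containing $s$ are zero. Every marked clique has a vertex that is not idle. We claim that
\begin{equation}\label{eq:idle}
\sum_{(q,s):\ s\text{ idle in }q}f(q)\le|A| .
\end{equation}
Split the sum according to the block containing $s$. A block that misses $A$ contributes nothing, and a singleton block contributes at most $1$. In a block $B$ with $z_B>0$, the ends of a marked pair inside $B$ are not idle. So $B$ contributes at most
\[
\sum_{s\in B}\ell(s)-2\sum_{e\subseteq B}m(e)\le|B|-(|B|-1)=1 .
\]
This proves \eqref{eq:idle}.

Say that $x\in A$ is \emph{generic} for $q$ if $x\notin Q$ and $\lambda_{xv}=0$ for all $v\in Q$. Since $\sum_vp(xv)\le r-1$, at most $(r-1)/\eta$ vertices $v$ have $\lambda_{xv}>0$. Hence the marked cliques for which a given $x$ is not generic have total weight at most $1+(r-1)/\eta\le r/\eta$.

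For used $q$ and $s\in Q$, let $P(q,s)$ be the set of $x\in A$ that are generic for $q$ and adjacent to every vertex of $Q\sm\{s\}$. In the next two claims, deleting a vertex from a marked clique also deletes the mark at that vertex, if there is one.

\smallskip
\emph{Claim 1. If $P(q,s)\ne\emptyset$, then $s$ is idle in $q$.}
Replace $s$ by some $x\in P(q,s)$, marking no pair at $x$. The new terms in the cost are zero. If $s$ were not idle, the new marked clique would cost less than $1$.

\smallskip
\emph{Claim 2. $P(q,s)$ is independent.}
Suppose that $x,x'\in P(q,s)$ are adjacent. Choose $v\in Q$ that is not idle. By Claim~1, $v\ne s$. Replace $s,v$ by $x,x'$ and mark the pair $xx'$. Again all new terms are zero, and a positive term has been removed. The new marked clique costs less than $1$, a contradiction.

\smallskip
For $x\in A$ let $h(x)=\sum_{(q,s):\,x\in P(q,s)}f(q)$. By Claim~2, each $x\in P(q,s)$ has $\alpha(x)\ge|P(q,s)|$. Together with Claim~1 and \eqref{eq:idle}, this gives
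\[
\sum_{x\in A}\frac{h(x)}{\alpha(x)}
=\sum_{(q,s)}f(q)\sum_{x\in P(q,s)}\frac1{\alpha(x)}\le|A| .
\]
So we may fix $x\in A$ with $h(x)\le\alpha(x)$.

Let $q$ be a used marked clique for which $x$ is generic. Then $x$ has a non-neighbour in $Q$, since otherwise Claim~1 would make every vertex of $Q$ idle. If $x$ has exactly one non-neighbour $s$ in $Q$, then $x\in P(q,s)$. Therefore
\[
n-d(x)\ \ge\sum_{v\notin N(x)}\ell(v)=\sum_qf(q)\,|Q\sm N(x)|\ \ge\ 2\bigl(|f|-r/\eta\bigr)-h(x).
\]
It follows that $2(|f|-r/\eta)\le n-d(x)+\alpha(x)\le\rho(G)$.
\end{proof}

\begin{corollary}\label{cor:frac}
If $\rho(G)/2+r/\eta+1<n/r$, then $F_\eta(G)=n/r$.
\end{corollary}

\begin{proof}
In $K_n$, spread total weight $n/r$ uniformly over the $r$-cliques with no marked pairs. Then $p(e)=(r-1)/(n-1)\le r/n\le\eta$, so $F_\eta(K_n)=n/r$. Now delete edges one at a time until $G$ is reached. Each deletion lowers $F_\eta$ by at most $1$, and every intermediate graph $G'$ has $\rho(G')\le\rho(G)$. By Lemma~\ref{lem:gap}, $F_\eta(G')$ is either $n/r$ or less than $n/r-1$. So it never drops.
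\end{proof}

\section{Rounding}\label{sec:round}

We first show that a point of the matching polytope of a bounded-degree graph can be approximately realised by a random matching with only short-range dependence.

\begin{lemma}\label{lem:local}
For every integer $d\ge1$ and $0<\theta<1$ there is $R=R(d,\theta)$ with the following property. Let $H$ be an $n$-vertex graph of maximum degree at most $d$, and let $m$ be a convex combination of matchings of $H$. Then there is a random matching $X$ of $H$ such that:
\begin{enumerate}
\item[(i)] $\sum_{e\in E(H)}|\PP(e\in X)-m(e)|\le\theta n$;
\item[(ii)] if vertex sets $S,S'$ are at distance greater than $R$ in $H$, then the set of edges of $X$ meeting $S$ is independent of the set of edges of $X$ meeting $S'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $N=\lceil(2d/\theta)^2\rceil$ and $\tau=\theta/(4Nd)$. Choose an integer $L\ge1$ with $(L+1)(1-\tau)^{L+1}\le\tau$.

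Sample $N$ matchings independently from the convex combination, and let $\bar m$ be the average of their indicator functions. Then $\E|\bar m(e)-m(e)|\le N^{-1/2}$ for each edge $e$. So we can \emph{fix} matchings $M_1,\dots,M_N$ whose average satisfies $\sum_e|\bar m(e)-m(e)|\le dn/\sqrt N\le\theta n/2$.

Let $X_0=\emptyset$. For $i=1,\dots,N$, form $X_i$ from $X_{i-1}\cup M_i$, a disjoint union of paths and cycles, as follows. Delete each edge independently with probability $\tau$. Then delete every component with more than $L$ edges. In each remaining component, independently, keep the edges of $M_i$ with probability $1/i$, and otherwise keep the edges of $X_{i-1}$. The kept edges form a matching $X_i$. Set $X=X_N$.

An edge of $X_{i-1}\cup M_i$ lies in at most $L+1$ runs of $L+1$ consecutive edges. It is therefore lost in the two deletion steps with probability at most $\tau+(L+1)(1-\tau)^{L+1}\le2\tau$. Hence
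\[
\Bigl|\PP(e\in X_i)-\bigl(1-\tfrac1i\bigr)\PP(e\in X_{i-1})-\tfrac1i\one[e\in M_i]\Bigr|\le2\tau .
\]
By induction $|\PP(e\in X)-\bar m(e)|\le2N\tau$, and summing over the edges gives (i).

For (ii), attach independent coins for every round to every edge of $H$, and let each component use the coin of its first edge in a fixed ordering. Whether $e\in X_i$ is then determined by $X_{i-1}$ and the coins within distance $L+2$ of $e$. So whether $e\in X$ is determined by the coins within a distance of $e$ bounded in terms of $N$ and $L$. This gives (ii) for a suitable $R$.
\end{proof}

\begin{lemma}\label{lem:round}
For every $0<\theta<1$ there is $\eta=\eta(r,\theta)\in(0,1]$ such that every $n$-vertex graph $G$ has a $K_r$-tiling with at least $F_\eta(G)-9\theta n$ members.
\end{lemma}

\begin{proof}
Take $\kappa$ from Theorem~\ref{thm:kahn}. For $0<\beta\le1$ and $d=\lfloor1/\beta\rfloor$, define
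\[
K(\beta)=(d+1)^{R(d,\theta)},\qquad C(\beta)=(\theta\beta)^{-r}.
\]
Let $J=\lceil1/\theta\rceil$. Choose $1=\beta_0>\beta_1>\dots>\beta_J>0$ so that each consecutive pair $(\beta,\beta')=(\beta_{j-1},\beta_j)$ satisfies
\begin{equation}\label{eq:scales}
2C(\beta)\beta'\le\kappa,\qquad 2rK(\beta)C(\beta)^2\beta'\le\theta^2 .
\end{equation}
Set $\eta=\beta_J$, and let $f$ be an optimal $\eta$-admissible weighting. Below, $m$ always refers to this original weighting. Since $\sum_em(e)\le n/2$, some consecutive pair $(\beta,\beta')$ satisfies
\[
\sum_{e:\ \beta'\le m(e)<\beta}m(e)\le\theta n .
\]
Fix this pair and write $K=K(\beta)$ and $C=C(\beta)$. Let $H$ be the graph on $V(G)$ formed by the pairs with $m(e)\ge\beta$. Its maximum degree is at most $\lfloor1/\beta\rfloor$.

\medskip\noindent
\emph{Step 1: keeping only the marks in $H$.}
Discard all marked cliques with a marked pair $e$ such that $\beta'\le m(e)<\beta$. This loses weight at most $\theta n$. Then erase the marks on all pairs with $m(e)<\beta'$, adding the weights of marked cliques that become equal. Now all marked pairs lie in $H$, and
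\begin{equation}\label{eq:light}
\text{each pair occurs unmarked with total weight at most }\eta+\beta'\le2\beta'.
\end{equation}

A \emph{cell} is an edge of $H$ or a singleton. There are at most $2n/\beta$ cells. Each marked clique $q$ is partitioned into cells, namely its marked pairs and its remaining singletons. We write $u\in q$ if $u$ is one of these. The \emph{load} of a cell $u$ is the total weight of the $q$ with $u\in q$. It is at most $a(u)$, where
\[
a(e)=m(e)\quad(e\in E(H)),\qquad a(\{v\})=1-\sum_{e\in E(H),\ e\ni v}m(e).
\]

By Theorem~\ref{thm:edmonds}, Lemma~\ref{lem:local} applies to the restriction of $m$ to $H$ and gives a random matching $X$. Let $\cP$ be the partition of $V(G)$ into the edges of $X$ and singletons, and put $\pi(u)=\PP(u\in\cP)$. By (i), $\sum_u|\pi(u)-a(u)|\le3\theta n$. Call two vertices \emph{close} if their distance in $H$ is at most $R$. Each vertex is close to at most $K$ vertices, itself included.

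\medskip\noindent
\emph{Step 2: cleaning.}
We make three deterministic reductions.
\begin{itemize}
\item Decrease weights until each cell $u$ has load at most $\pi(u)$. This can be done with loss at most $3\theta n$.
\item Discard all $q$ having a cell $u$ with $\pi(u)<\theta\beta$. This loses at most $(2n/\beta)\theta\beta=2\theta n$.
\item Discard all $q$ having two close vertices in different cells. By \eqref{eq:light} and \eqref{eq:scales}, this loses at most $2\beta'Kn\le\theta n$.
\end{itemize}
The resulting weighting $f'$ satisfies \eqref{eq:light} and $|f'|\ge|f|-7\theta n$. From now on we consider only $q$ with $f'(q)>0$.

\medskip\noindent
\emph{Step 3: sampling.}
For a cell $u$ with $\pi(u)>0$ put $I_u=\one[u\in\cP]/\pi(u)$, and define
\[
g(q)=f'(q)\prod_{u\in q}I_u,\qquad
Y_u=\sum_{q\ni u}\frac{f'(q)}{\pi(u)}\prod_{u'\in q,\ u'\ne u}I_{u'} .
\]
Then $g(q)\le Cf'(q)$, and the load of $u$ under $g$ is $\one[u\in\cP]\,Y_u$. By (ii) and the third reduction, the variables $I_u$ with $u\in q$ are mutually independent. Hence $\E|g|=|f'|$ and $\E Y_u\le1$. For the same reason, $Y_u$ is independent of the event $u\in\cP$.

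The summand of $Y_u$ indexed by $q$ lies in $[0,Cf'(q)]$. The summands indexed by $q=(Q,M)$ and $q'=(Q',M')$ are independent unless $Q'\sm u$ contains a vertex $w$ close to a vertex of $Q\sm u$. Given $q$, there are at most $rK$ choices for $w$. For each choice, the relevant $q'$ have total $f'$-weight at most $2\beta'$, because $w$ forms an unmarked pair in $q'$ with a fixed vertex of $u$. So
\[
\operatorname{Var}Y_u\le C^2\cdot 2rK\beta'\sum_{q\ni u}f'(q)\le\theta^2 .
\]
Writing $x^+=\max\{x,0\}$, we get $\E(Y_u-1)^+\le\theta$, and so
\[
\E\sum_{u\in\cP}(Y_u-1)^+\le\theta\sum_u\pi(u)\le\theta n .
\]
Fix an outcome with $|g|-\sum_{u\in\cP}(Y_u-1)^+\ge|f|-8\theta n$.

Regard each $q$ with $g(q)>0$ as the set of its cells. This gives a hypergraph with vertex set $\cP$ and edges of size at most $r$. Removing the excess weight at each overloaded cell turns $g$ into a fractional matching of total weight at least $|f|-8\theta n$. By \eqref{eq:light}, the edges containing two given cells have weight at most $2C\beta'\le\kappa$. Theorem~\ref{thm:kahn} gives a matching of size at least $(1-\theta)(|f|-8\theta n)\ge|f|-9\theta n$. Since $\cP$ is a partition, this is a $K_r$-tiling of $G$.
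\end{proof}

Corollary~\ref{cor:frac} and Lemma~\ref{lem:round}, with $\theta=\xi/(9r)$, give the following.

\begin{proposition}\label{prop:almost}
Let $\eps,\xi\in(0,1)$ and let $n$ be large. If $\rho(G)\le(2/r-\eps)n$, then $G$ has a $K_r$-tiling that misses at most $\xi n$ vertices. \qed
\end{proposition}

\section{Absorption}\label{sec:abs}

Call $G$ \emph{$k$-triangle-connected} if, for every set $W$ of at most $k$ vertices and every partition of $V(G)\sm W$ into two nonempty parts, some triangle of $G-W$ meets both parts. In this section we prove the following theorem, from which all our upper bounds follow.

\begin{theorem}\label{thm:general}
Let $r\ge3$ and $\eps>0$, and let $n$ be large and divisible by $r$. If $\rho(G)\le(2/r-\eps)n$ and $G$ is $\eps n$-triangle-connected, then $G$ has a $K_r$-factor.
\end{theorem}

For a clique $Q$ and $s\in Q$, let $P_s$ be the set of vertices whose only non-neighbour in $Q$ is $s$. Note that $s\in P_s$. If $P_s$ contains an edge $xx'$, then $(Q\sm\{s\})\cup\{x,x'\}$ is a clique of size $|Q|+1$.

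\begin{lemma}\label{lem:count}
Suppose that $\rho(G)\le(2/r-\eps)n$. Let $Q$ be an inclusion-maximal clique with $|Q|\le r$, and let $v\in Q$. If $P_s$ is independent for every $s\in Q\sm\{v\}$, then $|Q|=r$ and $|P_v|\ge\alpha(v)+r\eps n$.
\end{lemma}

\begin{proof}
Write $\rho=\rho(G)$. Every vertex has at least two non-neighbours in $Q$ or lies in some $P_s$. So every $S\subseteq V(G)$ satisfies
\[
2|S|\le\sum_{s\in Q}\bigl(|S\sm N(s)|+|S\cap P_s|\bigr).
\]
Each term with $s\ne v$ is at most $n-d(s)+\alpha(s)\le\rho$. For $S=N(v)$ the term with $s=v$ vanishes, so
\[
(|Q|-1)\rho\ge2d(v)\ge2n-2\rho>(r-2)\rho .
\]
Hence $|Q|=r$. Taking $S=V(G)$ now gives
\[
2n\le(r-1)\rho+n-d(v)+|P_v|\le r\rho-\alpha(v)+|P_v| ,
\]
and the bound on $|P_v|$ follows.
\end{proof}

A \emph{link} for two distinct vertices is an $(r-1)$-clique in their common neighbourhood.

\begin{lemma}\label{lem:links}
Suppose that $\rho(G)\le(2/r-\eps)n$.
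\begin{enumerate}
\item[(i)] For every vertex $v$, some $(r-1)$-clique in $N(v)$ has at least $\eps n/2$ common neighbours.
\item[(ii)] If $V(G)=X\cup Y$ is a partition and some triangle meets both parts, then some $x\in X$ and $y\in Y$ have a link.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $Q$ be a largest clique containing $v$. Then $P_s$ is independent for $s\ne v$. If $|Q|\le r$, Lemma~\ref{lem:count} shows that $Q\sm\{v\}$ is as required. Otherwise $N(v)$ contains an $r$-clique $Q'$. At most $r\rho(G)/2\le n-r\eps n/2$ vertices have two or more non-neighbours in $Q'$. Every other vertex is a common neighbour of one of the $r$ subsets of $Q'$ of size $r-1$. One of these subsets is therefore as required.

(ii) Let $Q$ be a largest clique meeting both parts, so $|Q|\ge3$. If $|Q|\ge r+1$, then $Q$ contains the required pair and link. Assume that $|Q|\le r$. Since $|Q|\ge3$, at most one of $Q\cap X$ and $Q\cap Y$ is a singleton. If one is, let $v$ be its vertex; otherwise let $v\in Q$ be arbitrary.

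For $s\ne v$, the set $Q\sm\{s\}$ meets both parts, so $P_s$ is independent by the choice of $Q$. By Lemma~\ref{lem:count}, $|Q|=r$ and $|P_v|>\alpha(v)$. As $v\in P_v$, there is an edge $xx'$ in $P_v$. The larger clique $(Q\sm\{v\})\cup\{x,x'\}$ must lie in one part, say $X$. Then $v\in Y$, and $Q\sm\{v\}$ is a link for $x$ and $v$.
\end{proof}

\begin{lemma}\label{lem:connect}
Let $G$ be as in Theorem~\ref{thm:general} and put $\zeta=\eps^2/(40r)$. Let $W$ be a set of at most $\zeta n/4$ vertices and let $u,v\notin W$ be distinct. Then there is a set $S$, disjoint from $W\cup\{u,v\}$ and with $|S|+1\le6r/\zeta$, such that both $G[S\cup\{u\}]$ and $G[S\cup\{v\}]$ have $K_r$-factors.
\end{lemma}

\begin{proof}
Let $\Gamma$ be the graph on $V(G)$ in which two vertices are adjacent if they have at least $\zeta n$ disjoint links. We first show that $\delta(\Gamma)\ge\zeta n$. Fix a vertex $w$ and let $k=\lfloor\eps n/(2r)\rfloor$. By \eqref{eq:inherit} and Lemma~\ref{lem:links}(i), we can greedily choose $k$ disjoint $(r-1)$-cliques in $N(w)$, each with at least $\eps n/8$ common neighbours. By averaging, at least $\eps n/16$ vertices are common neighbours of at least $\eps k/16\ge\zeta n$ of these cliques. So $d_\Gamma(w)\ge\eps n/16-1\ge\zeta n$.

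Next we join up the components of $\Gamma-W$. We construct pairs $e_1,e_2,\dots$ and disjoint sets $L_1,L_2,\dots$, all outside $W$, such that $L_j$ is a link for $e_j$, and no $L_j$ contains $u$, $v$ or an end of any of the pairs. After $i\ge0$ steps, put
\[
\Gamma_i=\Gamma-(W\cup L_1\cup\dots\cup L_i),\qquad
\Gamma_i^+=\Gamma_i+e_1+\dots+e_i .
\]
As long as $i\le2/\zeta+1$, we have $\delta(\Gamma_i)\ge\zeta n/2$. So each component of $\Gamma_i$ has more than $\zeta n/2$ vertices, and there are fewer than $2/\zeta$ components.

If $\Gamma_i^+$ is connected, stop. Otherwise split its vertex set into two nonempty unions of components, and remove $u$, $v$ and the ends of $e_1,\dots,e_i$. Both parts remain nonempty, and together they omit at most $\eps n/2$ vertices of $G$. By triangle-connectivity and \eqref{eq:inherit}, Lemma~\ref{lem:links}(ii) applies to the subgraph of $G$ that they induce. It gives a pair $e_{i+1}$ with one end in each part, and a link $L_{i+1}$ for it.

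For $j\le i$, the graph $\Gamma_i+e_1+\dots+e_{j-1}$ is a subgraph of $\Gamma_{j-1}^+$, so $e_j$ joins two of its components. Hence $\Gamma_i$ has more than $i$ components, and $i<2/\zeta$. The process therefore stops after fewer than $2/\zeta$ steps.

Let $u=w_0,w_1,\dots,w_h=v$ be a shortest path in the final graph $\Gamma_i^+$. The neighbourhoods of $w_0,w_3,w_6,\dots$ in that graph are disjoint, so $h\le6/\zeta$. For each edge of the path that is some $e_j$, use the link $L_j$. Every other edge of the path has at least $\zeta n$ disjoint links. For these edges, greedily choose links that avoid $W$, the path, the sets $L_j$ and each other.

Let $S$ consist of the $h$ links and $w_1,\dots,w_{h-1}$, so that $|S|+1=hr$. Adding $w_{j-1}$ to the link of $w_{j-1}w_j$ for every $j$ gives a $K_r$-factor on $S\cup\{u\}$. Adding $w_j$ instead gives one on $S\cup\{v\}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
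Let $\zeta$ be as above and $t=\lceil6r/\zeta\rceil$. Let $T=\{u_1,\dots,u_r\}$ be an $r$-set, and let $W\subseteq V(G)\sm T$ have size at most $\zeta n/8$. By \eqref{eq:inherit} and Lemma~\ref{lem:links}(i), there is an $r$-clique $Q=\{v_1,\dots,v_r\}$ outside $W\cup T$. Apply Lemma~\ref{lem:connect} to each pair $u_i,v_i$ in turn, obtaining disjoint sets $S_1,\dots,S_r$ outside $W\cup T\cup Q$. Put $S=Q\cup S_1\cup\dots\cup S_r$, so $|S|\le rt$.

The sets $S_i\cup\{v_i\}$ give a $K_r$-factor of $G[S]$. The sets $S_i\cup\{u_i\}$ together with $Q$ give one of $G[S\cup T]$. After adding further disjoint $r$-cliques outside $W\cup T$ if necessary, $S$ is a $t$-absorber for $T$ that avoids $W$.

It follows greedily that every $r$-set has at least $\gamma n$ disjoint $t$-absorbers, where $\gamma=\zeta/(10rt)$. Take $\xi$ and $Z$ from Lemma~\ref{lem:np}. By \eqref{eq:inherit} and Proposition~\ref{prop:almost}, $G-Z$ has a $K_r$-tiling that misses a set $U$ of at most $\xi n$ vertices. Since $r\mid n$, $r$ divides $|Z|+|U|$. So $G[Z\cup U]$ has a $K_r$-factor, which completes the tiling.
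\end{proof}

\section{Proofs of the main results}\label{sec:final}

\begin{proof}[Proof of Theorem~\ref{thm:clique}]
For every $r\ge3$ the hypotheses give $\rho(G)\le(2/r-\eps)n$ and $\delta(G)\ge(1/2+\eps)n$. If $|W|\le\eps n$, then $\delta(G-W)>(n-|W|)/2$. So $G-W$ is connected and each of its edges lies in a triangle. Thus $G$ is $\eps n$-triangle-connected, and Theorem~\ref{thm:general} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tri}]
Write $\alpha=\alpha(G)$. We have $\rho(G)\le(2/3-\eps)n$. Also $\alpha\le n-\delta(G)$, which gives $\alpha\le n/3$.

Suppose first that $G$ is $(\eps n/100)$-triangle-connected. Delete at most two vertices to make the order divisible by $3$, and apply Theorem~\ref{thm:general} with $\eps/200$ in place of $\eps$. This gives (a) and (b).

Otherwise there is a partition $V(G)=W\cup X\cup Y$, with $|W|\le\eps n/100$ and $X,Y\ne\emptyset$, such that no triangle of $G-W$ meets both $X$ and $Y$. Put $\sigma=\eps n/2$, and write $d_S(v)=|N(v)\cap S|$. Every vertex $v$ of $G$ satisfies
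\begin{equation}\label{eq:deg}
d_X(v)+d_Y(v)\ge n/3+\alpha+\sigma .
\end{equation}
We claim that every $x\in X$ satisfies
\begin{equation}\label{eq:side}
d_X(x)\ge\max\bigl\{|X|/2,\ |X|/3+\alpha\bigr\}+\sigma .
\end{equation}
The set $N(x)\cap Y$ is independent, so $d_Y(x)\le\alpha$ and $d_X(x)\ge n/3+\sigma$. Likewise $d_Y(y)\ge n/3+\sigma$ for $y\in Y$. Hence $n/3+\sigma\le|X|,|Y|\le2n/3$, which gives the first bound in \eqref{eq:side}.

For the second bound, let $b=d_Y(x)$. If $b=0$ it follows from \eqref{eq:deg}. Otherwise choose $y\in N(x)\cap Y$. The vertices $x$ and $y$ have no common neighbour in $X\cup Y$. This has two consequences. First, $2(n/3+\alpha)\le n$ by \eqref{eq:deg}, so $b\le\alpha\le n/6$. Second, $|Y|\ge b+d_Y(y)\ge b+n/3$. Therefore
\[
|X|/3\le2n/9-b/3\le n/3-b .
\]
Now \eqref{eq:deg} gives $d_X(x)\ge n/3-b+\alpha+\sigma\ge|X|/3+\alpha+\sigma$. This proves \eqref{eq:side}, and the same statement holds for $Y$.

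By \eqref{eq:deg} and $\alpha\le n/3$, each $w\in W$ has at least $\alpha+\sigma/2$ neighbours in $X$ or in $Y$. Assign $w$ to such a side. This gives a partition $V(G)=X^*\cup Y^*$ with $X\subseteq X^*$ and $Y\subseteq Y^*$.

As in \cite{BMMM}, we choose a set $S$ of at most six vertices such that $3$ divides both $|X^*\sm S|$ and $|Y^*\sm S|$. For (a), take at most two vertices from each side. For (b), take $S=\emptyset$ if $3$ divides $|X^*|$. Otherwise we may assume that $|X^*|\equiv1$ and $|Y^*|\equiv2\pmod3$. Since $(X^*,Y^*)$ is not a divisibility barrier, there is a triangle with exactly two vertices in $Y^*$, or there are two disjoint triangles each with exactly two vertices in $X^*$. Let $S$ be the vertex set of this triangle or pair of triangles. In all cases it remains to find a triangle factor of $G-S$.

Cover the vertices $w\in W\sm S$ greedily by disjoint triangles avoiding $S$. For each $w$, use an edge in $N(w)\cap X$ if $w\in X^*$, and an edge in $N(w)\cap Y$ if $w\in Y^*$. At most $2|W|+6<\sigma/2$ vertices of $X\cup Y$ are ever unavailable. So more than $\alpha$ suitable neighbours of $w$ remain, and they span an edge.

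Let $X'\subseteq X$ and $Y'\subseteq Y$ be the sets of vertices of $G-S$ that are still uncovered. Their sizes are divisible by $3$ and at least $n/3$. By \eqref{eq:side},
\[
\delta(G[X'])\ge\max\bigl\{|X'|/2,\ |X'|/3+\alpha\bigr\}+\eps n/4,
\]
and similarly for $Y'$. By Theorem~\ref{thm:clique} with $r=3$ and $\eps/4$ in place of $\eps$, both $G[X']$ and $G[Y']$ have triangle factors.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:reed}]
We may assume that $\eps\le1/4$. Put
\[
\rho=\max_{v\in V(H)}\bigl(d(v)+1+\omega(v)\bigr),\qquad
k=\lfloor\rho/2+\eps n\rfloor,\qquad r=\lceil1/\eps\rceil\ge4,\qquad N=rk .
\]
Since $2\le\rho\le2n$, we have $n\le N\le2rn$. Add $N-n$ isolated vertices to $H$, and let $G$ be the complement of the resulting graph. For large $n$,
\[
\rho(G)=\rho\le2k-\eps n\le\Bigl(\frac2r-\frac{\eps}{2r}\Bigr)N .
\]
By Theorem~\ref{thm:clique}, $G$ has a $K_r$-factor. Its $k$ cliques partition $V(H)$ into at most $k$ independent sets of $H$.
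\end{proof}

\end{document}
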